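\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Existence and Uniqueness for the 2d Euler Equations with\\
$\sqrt{\log}$ Singularities in the Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove local existence, uniqueness and stability for the 2d Euler equations when the initial vorticity lies in a Banach space $X$, with $B^2_{1,1}\subset X\subset B^2_{1,\infty}$, which contains singularities of size $\sqrt{\log(1/|x|)}$. No symmetry or sign is assumed, and the singular points may be dense. The classes of Yudovich and Vishik reach only the $\log\log$ scale. Our solutions keep their vorticity in $BMO$ and are unique among all weak solutions obeying the energy inequality. The proof measures how the flow changes the areas of small triangles, a quantity which is insensitive to linear stretching. It is controlled by a Biot--Savart estimate that is uniform over all area-preserving linear changes of variables.
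\end{abstract}

\section{Introduction}

The velocity $u$ and pressure $p$ of an ideal incompressible fluid filling the plane satisfy
\begin{equation}\label{Euler}
\partial_t u+u\cdot\nabla u+\nabla p=0,\qquad \nabla\cdot u=0 .
\end{equation}
In terms of the vorticity $\omega=\nabla^\perp\cdot u$, the system becomes
\begin{equation}\label{Vort}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}

Yudovich \cite{Y1} showed that bounded, integrable vorticity gives rise to a unique global solution. It is a long-standing problem to determine which unbounded vorticities still do so, even for a short time. In \cite{Y2}, Yudovich allowed data with $\|\omega_0\|_{L^p}\le\Theta(p)$, provided that
\begin{equation}\label{Yud}
\int^\infty\frac{dp}{p\,\Theta(p)}=\infty .
\end{equation}
This admits $\log\log(1/|x|)$, but no power of it larger than one. Vishik \cite{V} obtained local existence and uniqueness when the Littlewood--Paley pieces of the data satisfy $\sum_{j\le N}\|\Delta_j\omega_0\|_{L^\infty}=O(\log N)$. The $BMO$-type classes of Bernicot and Keraani \cite{BK} and of Bernicot and Hmidi \cite{BH}, and the singular vortices of Drivas, Elgindi and La \cite{DEL}, also belong to the $\log\log$ scale.

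Much less is known for stronger singularities. There are uniqueness theorems for solutions whose vorticity stays in $BMO$ or in slightly larger spaces \cite{V,IKKL}. These theorems do not produce such a solution, and Shikh Khalil \cite{SK} has shown that the $BMO$ norm can inflate in arbitrarily short time. Other positive results concern data with a prescribed structure, such as the algebraic singularities of Elgindi, Murray and Said \cite{EMS} and the stationary vortex arrays of Hou, Qin, Song and Zhang \cite{HQSZ1}, or generic data in the sense of Baire, as in Galeati \cite{G}. Some restriction is necessary. Uniqueness was recently shown to fail for the unforced equations with $L^p$ vorticity \cite{Ch,Co,HQSZ2}, and in \cite{Ch} the vorticity lies in every $L^p$ with $p<\infty$.

This leaves open whether uniqueness can hold throughout a translation invariant Banach space of vorticities which contains a positive power of $\log(1/|x|)$. We show here that it can, locally in time, for every power up to $\frac12$.

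\subsection{Statement of the main result}

Let $\Delta_j$, $j\ge0$, be the inhomogeneous Littlewood--Paley projections, and let $X$ be the space defined by the norm
\[
\|f\|_X=\sup_{k\ge0}\ \sum_{k^2\le j<(k+1)^2}4^j\|\Delta_jf\|_{L^1(\R^2)} .
\]
We have $B^2_{1,1}\subset X\subset B^2_{1,\infty}$, and $f\in X$ whenever $4^j\|\Delta_jf\|_{L^1}\le C(1+j)^{-1/2}$. For $r>0$ we set
\[
\ell(r)=\sqrt{1+\log_2^+(1/r)} .
\]
A weak solution $v\in L^\infty(0,T;L^2)$ of \eqref{Euler} with datum $v_0$ is called \emph{admissible} if $\|v(t)\|_{L^2}\le\|v_0\|_{L^2}$ for almost every $t$.

\begin{theorem}\label{main}
For each $0<\alpha<1$ there are constants $c,C>0$ with the following property. Let $u_0\in L^2(\R^2)$ be divergence free, with vorticity $\omega_0=f+h$, where
\[
\|f\|_X+\|h\|_{C^\alpha}+\|h\|_{L^1}\le M,
\]
and let $T=c/M$. Then \eqref{Euler} has an energy conserving weak solution $u\in C([0,T];L^2)$ with datum $u_0$, and:
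\begin{enumerate}
\item[(i)] For all $t\in[0,T]$ and $x\ne y$,
\[
\|\omega(t)\|_{BMO}\le CM,\qquad |u(t,x)-u(t,y)|\le CM\,|x-y|\,\ell(|x-y|).
\]
\item[(ii)] If $d>0$ and $v$ is an admissible weak solution on $[0,T]$ with $\|v_0-u_0\|_{L^2}\le d$, then for almost every $t$,
\[
\|v(t)-u(t)\|_{L^2}\le C\,d\,e^{C\ell(d/M)} .
\]
\end{enumerate}
In particular, $u$ is the only admissible weak solution on $[0,T]$ with datum $u_0$.
\end{theorem}

\begin{remark}\label{examples}
By Lemma \ref{ex} below, $X$ contains every $f\in C^3(\R^2\setminus\{0\})$ which is supported in the unit ball and satisfies
\begin{equation}\label{conormal}
|\nabla^nf(x)|\le \frac{C}{|x|^{n}\,\ell(|x|)},\qquad n=1,2,3 .
\end{equation}
For instance, near the origin we may take
\[
f(x)=\sqrt{\log\frac1{|Ax|}}+\frac{g(x/|x|)}{\sqrt{\log(1/|x|)}}
\]
with any invertible matrix $A$ and any smooth $g$. Here $\|f\|_{L^p}\approx\sqrt p$ for large $p$, so that \eqref{Yud} fails, and $\sum_{j\le N}\|\Delta_jf\|_{L^\infty}\approx\sqrt N$. The space $X$ is stable under convolution with finite signed measures. It therefore contains functions which are unbounded on every open set. Compactly supported data have finite energy once $h$ is used to cancel the mean.
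\end{remark}

\begin{remark}
The modulus of continuity in (i) is sharp. It is attained by any compactly supported radial steady state of mean zero whose vorticity equals $\sqrt{\log(1/|x|)}$ near the origin.
\end{remark}

\begin{remark}
The result is local in time, and we do not claim that $\omega(t)$ remains in $X$. Critical Besov norms with summability index larger than one are known to inflate \cite{BL}. Our argument does not cover all of $B^2_{1,\infty}$, nor general vorticity in $H^1$.
\end{remark}

\subsection{Comparison with the classical estimates and the effect of stretching}

The following heuristic shows the difficulty. Suppose that the data oscillate by $\sigma\approx n^{-1/2}$ on each dyadic scale near $2^{-n}$, and that the flow distorts lengths on this scale by a factor $2^S$. The flow can then bring together fluid from $S$ different scales, and so raise the oscillation per scale to $\sigma(1+S)$. Summing the contributions of $n$ scales to the velocity gradient gives
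\[
\frac{dS}{dt}\lesssim\sqrt n\,(1+S).
\]
This yields the log-Lipschitz bound $S\lesssim n$ only on a time interval which shrinks to zero as $n\to\infty$.

We prove a bound corresponding to $dS/dt\lesssim\sqrt n$ on a fixed interval. The loss above is avoided because neighbouring scales are stretched by almost the same linear map, and the velocity gradient generated by a stretched bump is bounded independently of the stretching. The weakening of the strain by deformation has been observed in ill-posedness constructions, see \cite{BC,SK}. Here we use the geometry of the deformation to obtain upper bounds for arbitrary data in $X$.

\subsection{A brief discussion of the proof}

We write $f$ as a sum of bumps, and we propagate the following property of the flow map $\Phi$: it changes the area of any triangle of diameter $\rho$ by at most $\rho^2\ep(\rho)$, up to a small constant. In the model case $\ep=1/\ell$. The property implies that, on each ball, $\Phi$ is an area-preserving affine map composed with a map close to the identity. The linear part $F$ can be very large, but it changes slowly from one scale to the next. Iterated affine normalizations of this kind are familiar from Caffarelli's work on the Monge--Amp\`ere equation \cite{Ca}.

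Areas may be computed in the coordinates $z=F^{-1}x$. There the bumps are nearly undeformed, and the Green function is $\frac1{2\pi}\log|Fz|$. The corresponding elliptic operator degenerates as $\|F\|\to\infty$. Nevertheless each dyadic piece of its Biot--Savart kernel is bounded and concentrated near a strip, uniformly in $F$. On compactly supported functions it therefore loses no derivatives.

As a result, each bump much larger than the triangle contributes only a multiple of the area defect which is already present. Only about $S\lesssim n\sigma$ larger scales matter. We are led to $d\ep/dt\lesssim\sigma+n\sigma^2\ep$, which closes when $\sigma\lesssim n^{-1/2}$. This is the origin of the exponent $\frac12$.

\subsection{Organization}

In Section \ref{Data} we decompose the data. Section \ref{Elliptic} contains the elliptic estimates which are uniform in $F$. In Section \ref{Flow} we describe maps which almost preserve the areas of triangles. Section \ref{Area} bounds the rate at which these areas change, and Section \ref{Main} completes the proof of Theorem \ref{main}.

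\subsection{Notation}

Constants $c,C$ depend at most on $\alpha$. We fix $\eta=\frac1{100}$. We write $S_N=\sum_{j\le N}\Delta_j$, and $[g]_\beta$ for the H\"older seminorm of exponent $\beta\in(0,1]$. For $F\in SL_2=SL_2(\R)$, the operator norm satisfies $\|F^{-1}\|=\|F\|$. We set
\[
x\wedge y=\det(x,y),\qquad [x_1,x_2,x_3]=(x_2-x_1)\wedge(x_3-x_1),\qquad m(r,s)=\min\Big(\frac rs,\frac sr\Big).
\]
Note that $m(r,s)m(s,r')\le m(r,r')$. For $s\le r$ we have $\ell(s)^2-\ell(r)^2\le\log_2(r/s)$, and hence
\begin{equation}\label{ell}
0\le\ell(s)-\ell(r)\le\log_2\frac rs,\qquad \ell(r)-\ell\big(2^{\ell(r)}r\big)\le1 .
\end{equation}
Finally, we use the classical bounds (see \cite{MB}), valid for $0<\beta<1$ and $w\in C^\beta\cap L^1$:
\begin{equation}\label{classical}
\begin{aligned}
\|K*w\|_{L^\infty}&\le C\|w\|_{L^1\cap L^4}, &\qquad \|K*w\|_{L^\infty}&\le C\|w\|_{L^1}^{1/2}\|w\|_{L^\infty}^{1/2},\\
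[\nabla K*w]_\beta&\le C_\beta[w]_\beta, & \|\nabla K*w\|_{L^\infty}&\le C_\beta\|w\|_{C^\beta\cap L^1}.
\end{aligned}
\end{equation}

\section{Decomposition of the Data}\label{Data}

In this section we split $f$ into bumps and choose the weight $\ep$. We assume $\|f\|_X\le1$ and put $\mu_j=4^j\|\Delta_jf\|_{L^1}\le1$. Counting the blocks $[k^2,(k+1)^2)$ which meet a given range of indices, we find
\begin{equation}\label{blocks}
\sum_{s\le2^{-j}\le r}\mu_j\le C\big(1+\ell(s)-\ell(r)\big),\qquad 0<s\le r .
\end{equation}

An \emph{atom} of radius $R$ and centre $b$ is a $C^2$ function $\varphi$, supported in $\overline B(b,R)$, with $\|\nabla^n\varphi\|_{L^\infty}\le R^{-n}$ for $n=0,1,2$. The next lemma is a simple case of the standard atomic decomposition \cite{FJ}.

\begin{lemma}\label{atoms}
We can write $\Delta_jf=\sum_{q\in\mathbb Z^2}\lambda_{j,q}\varphi_{j,q}$, where the $\varphi_{j,q}$ are atoms of radius $2^{-j}$ and $\sum_q|\lambda_{j,q}|\le C\mu_j$. In particular $\|\Delta_jf\|_{L^p}\le C4^{-j/p}$ for $1\le p\le\infty$.
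\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(B(0,1))$ with $\sum_q\chi(\cdot-q)=1$. We have $\Delta_jf=4^j\zeta(2^j\cdot)*\Delta_jf$ for a fixed Schwartz function $\zeta$. Thus, for $n\le2$ and $x\in B(2^{-j}q,2^{-j})$,
\[
2^{-jn}|\nabla^n\Delta_jf(x)|\le C4^j\int\frac{|\Delta_jf(y)|}{(1+|2^jy-q|)^3}\,dy .
\]
Let $\lambda_{j,q}$ be a large constant multiple of the right side. Then $\chi(2^jx-q)\Delta_jf$ equals $\lambda_{j,q}$ times an atom, and $\sum_q\lambda_{j,q}\le C\mu_j$.
\end{proof}

Our weight is a frequency envelope in the sense of Tao \cite{T}:
\[
\ep(r)=\frac1{\ell(r)}+\sum_{j\ge0}\mu_j\,m(r,2^{-j})^{1/8}.
\]

\begin{lemma}\label{weight}
For all $r,s>0$,
\begin{equation}\label{slow}
\frac1{\ell(r)}\le\ep(r)\le C,\qquad \ep(s)\le C\,m(r,s)^{-1/8}\ep(r).
\end{equation}
For $0<s\le r\le1$,
\begin{equation}\label{epsum}
\sum_{s\le2^{-i}\le r}\ep(2^{-i})\le C\big(1+\ell(s)-\ell(r)\big).
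\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{slow} follow from $\mu_j\le1$, from $m(r,s)m(s,2^{-j})\le m(r,2^{-j})$, and from $\ell(r)/\ell(s)\le1+|\log_2(r/s)|$. Let $I$ be the range of $i$ in \eqref{epsum}. The sum $\sum_{i\in I}(1+i)^{-1/2}$ obeys the stated bound. So does
\[
\sum_{i\in I}\sum_j\mu_j2^{-|i-j|/8}\le C+C\sum_{j\in I}\mu_j,
\]
by \eqref{blocks}.
\end{proof}

We end the section by checking the examples in Remark \ref{examples}.

\begin{lemma}\label{ex}
If $f\in C^3(\R^2\setminus\{0\})$ is supported in the unit ball and satisfies \eqref{conormal}, then $f\in X$.
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$, and set $P_i=f+\chi(2^ix)\big(f(2^{-i}e_1)-f\big)$. Then $P_0=0$ and $f=\sum_{i\ge0}f_i$, where $f_i=P_{i+1}-P_i$. The function $f_i$ is supported in $B(0,2^{1-i})$, and $|\nabla^nf_i|\le C2^{in}(1+i)^{-1/2}$ for $0\le n\le3$. We use $\|\Delta_jf_i\|_{L^1}\le C\|f_i\|_{L^1}$ for $j\le i$, and $\|\Delta_jf_i\|_{L^1}\le C8^{-j}\|\nabla^3f_i\|_{L^1}$ for $j>i$. This gives
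\[
4^j\|\Delta_jf\|_{L^1}\le C\sum_i2^{-|i-j|}(1+i)^{-1/2}\le C(1+j)^{-1/2}.\qedhere
\]
\end{proof}

\section{Elliptic Estimates}\label{Elliptic}

This section studies the Biot--Savart law after a linear change of variables $F\in SL_2$. All constants are independent of $F$. Let $G_F(z)=\frac1{2\pi}\log|Fz|$. For any function $\phi$ we have $\nabla^\perp(\phi\circ F)=F^{-1}(\nabla^\perp\phi)\circ F$. Therefore
\begin{equation}\label{change}
F^{-1}(K*w)\circ F=\nabla^\perp G_F*(w\circ F).
\end{equation}

Fix a real radial function $\psi\in C_c^\infty(B(0,1))$ with $\int\psi=0$, normalized so that $\int_0^\infty\hat\psi(s\xi)^2\frac{ds}s=1$ for $\xi\ne0$. Let $\psi_s=s^{-2}\psi(\cdot/s)$. If $v$ is continuous and vanishes at infinity, Calder\'on's formula
\begin{equation}\label{calderon}
v=\int_0^\infty\psi_s*\psi_s*v\,\frac{ds}s
\end{equation}
holds, with the improper integral converging uniformly. We set $k_s=\nabla^\perp G_F*\psi_s$.

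\begin{lemma}\label{kernel}
For $n=0,1,2$, all $s,L>0$ and all $z_0\in\R^2$,
\[
\|\nabla^nk_s\|_{L^\infty}\le Cs^{-1-n},\qquad \int_{B(z_0,L)}|\nabla^nk_s|\le CLs^{-n}.
\]
\end{lemma}

\begin{proof}
After a rotation, and up to an additive constant, $G_F(z)=\frac1{2\pi}\log|(z_1,\kappa z_2)|$ with $\kappa=\|F\|^{-2}\le1$. Since $k_s(z)=s^{-1}k_1(z/s)$, it suffices to prove
\[
|\nabla^nk_1(z)|\le C(1+|z_1|)^{-2}.
\]
If $|z_1|\ge2$, then $|\nabla^{n+2}G_F|\le C|z_1|^{-n-2}$ on $B(z,1)$, and the bound follows from $\int\psi=0$.

If $|z_1|\le2$, we put all derivatives on $\psi$. This gives $|\nabla^nk_1(z)|\le C\int_{B(z,1)}|G_F-\gamma|$ for every constant $\gamma$. When $\kappa|z_2|\le2$, we have $|y_1|\le|(y_1,\kappa y_2)|\le6$ on $B(z,1)$, and we take $\gamma=0$. When $\kappa|z_2|>2$, the quantity $|(y_1,\kappa y_2)|$ lies between $\frac12\kappa|z_2|$ and $3\kappa|z_2|$ on $B(z,1)$, and we take $\gamma=\frac1{2\pi}\log(\kappa|z_2|)$. In both cases the integral is at most $C$.
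\end{proof}

\begin{lemma}\label{lip}
Let $g$ be supported in a ball of radius $R$, with $|g|\le1$ and $[g]_{1/2}\le R^{-1/2}$. Then
\[
\|\nabla K*(g\circ F^{-1})\|_{L^\infty}\le C .
\]
\end{lemma}

\begin{proof}
By scaling we take $R=1$. Let $w=g\circ F^{-1}$. Up to a constant matrix times $w(x)$, the gradient at $x$ equals
\[
\lim_{\tau\to0}\int_{S^1}\Omega(\theta)\int_\tau^\infty w(x-r\theta)\,\frac{dr}r\,d\theta,
\]
where $\Omega$ is smooth and has mean zero. Put $z=F^{-1}x$ and $\theta'=F^{-1}\theta/|F^{-1}\theta|$. For small $\tau$, the inner integral is
\[
\int_{\tau|F^{-1}\theta|}^\infty g(z-r\theta')\,\frac{dr}r=-g(z)\log\big(\tau|F^{-1}\theta|\big)+O(1).
\]
Here we used the H\"older bound for $r\le1$ and the size of the support for $r\ge1$. As $\Omega$ has mean zero, we may replace $\tau$ in the logarithm by $1/\|F\|$. There is a unit vector $e$ with $|\theta\cdot e|\le|F^{-1}\theta|/\|F\|\le1$ for all $\theta$. The result follows since $\log|\theta\cdot e|$ is integrable on $S^1$.
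\end{proof}

\section{Flow Map Estimates}\label{Flow}

We now describe the maps which almost preserve the areas of triangles. For a diffeomorphism $\Phi$ of $\R^2$ with $\det\nabla\Phi=1$, we define
\[
\NN(\Phi)=\|\Phi-\mathrm{id}\|_{L^\infty}+\sup\frac{\big|[\Phi(a_1),\Phi(a_2),\Phi(a_3)]-[a_1,a_2,a_3]\big|}{\rho^2\ep(\rho)} .
\]
The supremum is taken over all $\rho>0$ and all triples of diameter at most $\rho$.

\begin{lemma}\label{frames}
There is an absolute constant $\delta\in(0,1)$ with the following property. If $\NN(\Phi)\le\delta$, then for every $a\in\R^2$ and $r>0$ there is a matrix $F=F(a,r)\in SL_2$ such that, for $|y|\le r$,
\begin{align}
\big|F^{-1}\big(\Phi(a+y)-\Phi(a)\big)-y\big|&\le r\min(1,\ep(r)),\label{forward}\\
\big|\Phi^{-1}\big(\Phi(a)+Fy\big)-a-y\big|&\le r\min(1,\ep(r)).\label{backward}
\end{align}
Moreover, for $s\le r$ and $|a-b|\le r$,
\begin{equation}\label{chain}
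\|F(a,r)^{-1}F(b,s)\|\le C2^{\eta(\ell(s)-\ell(r))},\qquad \|F(a,r)\|\le C2^{\eta\ell(r)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $P(y)=\Phi(a+y)-\Phi(a)$. We first find $F$ such that
\begin{equation}\label{fine}
|F^{-1}P(y)-y|\le C\delta r\ep(r)\qquad\text{for }|y|\le2r,
\end{equation}
with $C$ independent of $\delta$. If $r\ge1$, then $\ep(r)\ge1$ and we take $F=I$. Let $r<1$. By \eqref{slow},
\[
|P(y)\wedge P(y')-y\wedge y'|\le C\delta r^2\ep(r)\qquad\text{for }|y|,|y'|\le2r .
\]
Let $A$ be the matrix with columns $P(re_1)/r$ and $P(re_2)/r$. Then $\det A=1+O(\delta\ep(r))$, and Cramer's rule gives
\[
A^{-1}P(y)=\frac{\big(P(y)\wedge P(re_2),\ P(re_1)\wedge P(y)\big)}{r\det A}=y+O(\delta r\ep(r)).
\]
Thus $F=A/\sqrt{\det A}$ satisfies \eqref{fine}. For small $\delta$ this implies \eqref{forward}.

For $|y|\le r$ and small $\delta$, the map $y'\mapsto y+y'-F^{-1}P(y')$ sends $\overline B(0,2r)$ into itself. By Brouwer's theorem it has a fixed point $y'$. Then $\Phi(a+y')=\Phi(a)+Fy$ and $|y'-y|\le C\delta r\ep(r)$, which gives \eqref{backward}.

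Now let $r/2\le s\le r$ and $|a-b|\le r$. We compute $\Phi(b+se_i)-\Phi(b)$ from \eqref{fine}, once at $(a,r)$ and once at $(b,s)$. Comparing the results, we obtain
\[
F(a,r)^{-1}F(b,s)=I+O(\delta\ep(r)).
\]
For general $s\le r\le1$, we multiply these bounds along the chain $(a,r),(b,r),(b,r/2),\dots,(b,s)$. By Lemma \ref{weight},
\[
\|F(a,r)^{-1}F(b,s)\|\le\exp\big(C\delta(1+\ell(s)-\ell(r))\big).
\]
For small $\delta$, this is the first bound in \eqref{chain}. The case $r>1$ and the second bound follow, because $F(\cdot,r)=I$ and $\ell(r)=1$ for $r\ge1$.
\end{proof}

The number $\delta$ is fixed from now on. In the next two lemmas we assume that $\NN(\Phi)\le\delta$.

\begin{lemma}\label{crude}
If $|x-y|\le s$, then
\begin{equation}\label{modulus}
|\Phi(x)-\Phi(y)|+|\Phi^{-1}(x)-\Phi^{-1}(y)|\le C2^{\eta\ell(s)}s .
\end{equation}
If $\varphi$ is an atom of radius $R$ and $h\in C^\alpha$, then
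\begin{equation}\label{holder}
[\varphi\circ\Phi^{-1}]_{1/2}\le C2^{\eta\ell(R)}R^{-1/2},\qquad \|h\circ\Phi^{-1}\|_{C^{\alpha/2}}\le C\|h\|_{C^\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
For $\Phi$, use \eqref{forward} and \eqref{chain} with $r=s$. For $\Phi^{-1}$, take $a=\Phi^{-1}(x)$ and $r=C2^{\eta\ell(s)}s\ge s$. Then $|F(a,r)^{-1}(y-x)|\le r$ by \eqref{chain}, and \eqref{backward} applies.

For $s\le R$, \eqref{ell} gives $2^{\eta\ell(s)}s/R\le2^{\eta\ell(R)}(s/R)^{1-\eta}$. Together with $|\varphi|\le1$, this proves the first bound in \eqref{holder}. The second follows from $2^{\eta\ell(s)}s\le Cs^{1/2}$ for $s\le1$.
\end{proof}

The next lemma shows that a single matrix normalizes $\Phi$ over about $\ell(\rho)$ consecutive scales. Given $a_*\in\R^2$ and $\rho>0$, we set
\begin{equation}\label{window}
R_*=2^{\ell(\rho)}\rho,\qquad F=F(a_*,R_*),\qquad \Psi=F^{-1}\Phi,\qquad E(s)=\max(1,\rho/s)^\eta .
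\end{equation}

\begin{lemma}\label{near}
There are absolute constants $c_1\in(0,\frac1{16}]$ and $\rho_0\in(0,1)$ such that the following holds for $\rho\le\rho_0$. The set $\Psi(\overline B(a_*,\rho))$ has diameter at most $C\rho$. Let $\varphi$ be an atom of radius $R\le c_1R_*$ with centre in $\overline B(a_*,R_*/2)$, and let $g=\varphi\circ\Psi^{-1}$. Then $g$ is supported in a ball of radius $CE(R)R$, and for all $z\in\R^2$ and $|y|\le s\le R$,
\begin{align}
|g(z+y)-g(z)|&\le CE(s)\frac sR,\label{first}\\
|g(z+y)+g(z-y)-2g(z)|&\le CE(s)^2\,m(s,\rho)^{-1/8}\,\frac sR\Big(\ep(\rho)+\frac sR\Big).\label{second}
\end{align}
\end{lemma}

\begin{proof}
Let $a\in\overline B(a_*,R_*)$. By \eqref{chain} and \eqref{ell}, there is an absolute constant $C_1\ge1$ with
\begin{equation}\label{compare}
\|F^{-1}F(a,r)\|=\|F(a,r)^{-1}F\|\le C_1E(r)\qquad\text{for all }r\le R_* .
\end{equation}
Take $c_1=1/(16C_1)$, and take $\rho_0$ so small that $\rho\le c_1R_*$ whenever $\rho\le\rho_0$.

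Let $|y|\le s\le c_1R_*$ and put $r=C_1E(s)s$. Then $s\le r\le C_1\max(s,\rho)\le R_*/16$. From \eqref{forward} and \eqref{compare} at scale $s$,
\begin{equation}\label{psif}
|\Psi(a+y)-\Psi(a)|\le2r .
\end{equation}
This proves the statements on the diameter and on the support. Next, $y'=F(a,r)^{-1}Fy$ satisfies $|y'|\le C_1E(r)s\le r$. We apply \eqref{backward} to $\pm y'$. For the vectors $p_\pm=\Psi^{-1}(\Psi(a)\pm y)-a$, this gives
\begin{equation}\label{psib}
|p_\pm|\le2r,\qquad |p_++p_-|\le2r\ep(r).
\end{equation}

Now let $s\le R$. In proving \eqref{first} and \eqref{second}, we may assume that $z$ lies within distance $s$ of the support of $g$. By \eqref{psib}, the point $a=\Psi^{-1}(z)$ then lies within $R_*/8$ of the support of $\varphi$. In particular $a\in B(a_*,R_*)$, and \eqref{psib} holds at $a$. Since $g(z\pm y)=\varphi(a+p_\pm)$, we obtain \eqref{first}. Taylor's formula gives
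\[
|g(z+y)+g(z-y)-2g(z)|\le C\Big(\frac{r\ep(r)}R+\frac{r^2}{R^2}\Big).
\]
Finally, $m(r,\rho)\ge m(s,\rho)/C_1$, so that $\ep(r)\le Cm(s,\rho)^{-1/8}\ep(\rho)$ by \eqref{slow}. This proves \eqref{second}.
\end{proof}

\section{Area Estimate}\label{Area}

In this section we bound the rate of change of the area of a triangle carried by the fluid. If three points $x_1,x_2,x_3$ move with a vector field $v$, the derivative of $[x_1,x_2,x_3]$ is
\[
D[v]=\big(v(x_2)-v(x_1)\big)\wedge(x_3-x_1)+(x_2-x_1)\wedge\big(v(x_3)-v(x_1)\big).
\]
For affine $v$ this equals $(\nabla\cdot v)[x_1,x_2,x_3]$. Suppose that $v$ is divergence free and that the triangle has diameter at most $d$. Estimating $D[v]$ directly, or after subtracting the first order Taylor polynomial of $v$ at $x_1$, we get
\begin{equation}\label{D}
|D[v]|\le Cd\|v\|_{L^\infty},\qquad |D[v]|\le Cd^{2+\beta}[\nabla v]_\beta\quad(0<\beta\le1).
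\end{equation}
The seminorm need only be taken over the convex hull of the three points. Moreover, $D$ is unchanged if we replace $v$ by $F^{-1}v\circ F$ and $x_i$ by $F^{-1}x_i$, for any $F\in SL_2$.

\begin{proposition}\label{area}
Let $\|f\|_X+\|h\|_{C^\alpha}+\|h\|_{L^1}\le1$ and $\NN(\Phi)\le\delta$. For $N\ge0$, let
\[
u=K*\big((S_Nf+S_Nh)\circ\Phi^{-1}\big).
\]
Then $\|u\|_{L^\infty}\le C$. If $\{a_1,a_2,a_3\}$ has diameter at most $\rho$ and $x_i=\Phi(a_i)$, then
\[
|D[u]|\le C\rho^2\ep(\rho).
\]
The constant does not depend on $N$.
\end{proposition}

\begin{proof}
The bound on $\|u\|_{L^\infty}$ follows from \eqref{classical} and Lemma \ref{atoms}, since $\Phi$ preserves measure. Let $\rho_1\le\rho_0$ be a small absolute constant. If $\rho>\rho_1$, then $|D[u]|\le C(\rho+2\delta)\le C\rho^2\ep(\rho)$. We therefore assume that $\rho\le\rho_1$.

We write $\ell=\ell(\rho)$ and use the notation \eqref{window} with $a_*=a_1$. By \eqref{modulus},
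\begin{equation}\label{diam}
\operatorname{diam}\{x_1,x_2,x_3\}\le C2^{\eta\ell}\rho .
\end{equation}
We decompose $S_Nf$ by Lemma \ref{atoms}. An atom of radius $R$ is called \emph{large} if $R>c_1R_*$. Otherwise it is called \emph{near} if its centre lies in $\overline B(a_1,R_*/2)$, and \emph{far} if not. Accordingly,
\[
D[u]=I_1+I_2+I_3+I_4,
\]
where the four terms come from the near atoms, the large atoms, the far atoms and $S_Nh$. For an atom $\varphi$ we write $u_\varphi=K*(\varphi\circ\Phi^{-1})$.

\medskip\noindent\textbf{Estimate on $I_1$.}
Let $\varphi$ be a near atom of radius $R$, and let $g=\varphi\circ\Psi^{-1}$. By \eqref{change}, $D[u_\varphi]=D[v]$, where $v=\nabla^\perp G_F*g$ and the right side is evaluated on the points $\Psi(a_i)$. By Lemma \ref{near}, these points form a triangle of diameter at most $C\rho$. By \eqref{calderon},
\[
v=\int_0^\infty v_s\,\frac{ds}s,\qquad v_s=k_s*(\psi_s*g),
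\]
and each $v_s$ is divergence free. Let $n\in\{0,2\}$.

For $s\ge R$, we use $\|g\|_{L^1}\le\pi R^2$ and the first bound in Lemma \ref{kernel}:
\[
\|\nabla^nv_s\|_{L^\infty}\le Cs^{-1-n}R^2\le Cs^{1-n}m(s,R).
\]
For $s\le R$, the function $\psi_s*g$ is supported in a ball of radius $CE(R)R$. Since $\psi$ is even and has mean zero,
\[
\psi_s*g(z)=\frac12\int\psi_s(y)\big(g(z+y)+g(z-y)-2g(z)\big)\,dy .
\]
We apply \eqref{second} and the second bound in Lemma \ref{kernel}. As $E(R)\le E(s)\le m(s,\rho)^{-\eta}$ and $3\eta+\frac18\le\frac14$, we obtain
\[
\|\nabla^nv_s\|_{L^\infty}\le CE(R)R\,s^{-n}\|\psi_s*g\|_{L^\infty}\le Cs^{1-n}m(s,\rho)^{-1/4}\big(\ep(\rho)+m(s,R)\big).
\]

We now use the first bound in \eqref{D} for $s\le\rho$, and the second, with $\beta=1$, for $s>\rho$. For every $s>0$ this gives
\[
|D[v_s]|\le C\rho^2\,m(s,\rho)^{3/4}\big(m(s,R)+\ep(\rho)\mathbf 1_{s\le R}\big).
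\]
Integrating against $ds/s$ and using $m(s,\rho)m(s,R)\le m(R,\rho)$, we find
\[
|D[u_\varphi]|\le C\rho^2\Big(m(R,\rho)^{1/2}+\ep(\rho)\min(1,R/\rho)^{1/2}\Big).
\]
We sum over the near atoms, recalling that $\mu_j\le1$:
\[
|I_1|\le C\rho^2\sum_j\mu_j\,m(2^{-j},\rho)^{1/2}+C\rho^2\ep(\rho)\Big(1+\sum_{\rho\le2^{-j}\le R_*}\mu_j\Big).
\]
The first sum is at most $\ep(\rho)$ by definition. The second is at most $C$, by \eqref{blocks} and \eqref{ell}. Hence $|I_1|\le C\rho^2\ep(\rho)$.

\medskip\noindent\textbf{Estimate on $I_2$.}
A large atom has $R>c_1R_*\ge\rho$, so $\ell(R)\le\ell$. We use \eqref{D} with $\beta=\frac12$, together with \eqref{classical}, \eqref{holder} and \eqref{diam}:
\[
|D[u_\varphi]|\le C(2^{\eta\ell}\rho)^{5/2}\,2^{\eta\ell}R^{-1/2}.
\]
Summing over $R=2^{-j}>c_12^\ell\rho$, we get $|I_2|\le C\rho^22^{(4\eta-\frac12)\ell}\le C\rho^2/\ell$.

\medskip\noindent\textbf{Estimate on $I_3$.}
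The support of a far atom is at distance at least $R_*/4$ from $a_1$. Let $d_*=c2^{-\eta\ell}R_*$ with $c$ small. If $\rho_1$ is small enough, then $d_*$ exceeds both $\rho$ and twice the right side of \eqref{diam}. By \eqref{modulus}, $\Phi^{-1}$ maps $B(x_1,d_*)$ into $B(a_1,R_*/4)$. Thus the support of $\varphi\circ\Phi^{-1}$ is at distance at least $d_*/2$ from the convex hull of $x_1,x_2,x_3$. On this hull $|\nabla^2u_\varphi|\le CR^2d_*^{-3}$, and \eqref{D} gives
\[
|D[u_\varphi]|\le C(2^{\eta\ell}\rho)^3R^2d_*^{-3}\le C\rho^22^{(6\eta-1)\ell}(R/R_*)^2 .
\]
Summing over $R=2^{-j}\le R_*$, we get $|I_3|\le C\rho^2/\ell$.

\medskip\noindent\textbf{Estimate on $I_4$.}
We have $\|S_Nh\|_{C^\alpha}\le C$. We use \eqref{D} with $\beta=\alpha/2$, together with \eqref{classical} and \eqref{holder}. Since $\rho=2^{1-\ell^2}$,
\[
|I_4|\le C(2^{\eta\ell}\rho)^{2+\alpha/2}\le C\rho^2/\ell .
\]

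As $1/\ell\le\ep(\rho)$, the four estimates prove the proposition.
\end{proof}

\section{Main Result}\label{Main}

We now apply these estimates to smooth approximate solutions and prove Theorem \ref{main}. Replacing $u(t,x)$ by $M^{-1}u(t/M,x)$, we may assume that $M=1$. The field $S_Nu_0$ belongs to every $H^k$. It therefore generates a global solution $u^N$ of \eqref{Euler}, which conserves energy and belongs to $C^1([0,\infty);H^k)$ for every $k$; see \cite{MB}. Let $\Phi_t$ be its flow. Then $u^N=K*\omega^N$ and $\omega^N(t)=(S_Nf+S_Nh)\circ\Phi_t^{-1}$.

\begin{proposition}\label{apriori}
There is $T>0$, depending only on $\alpha$, such that for all $N\ge0$ and $t\in[0,T]$,
\begin{gather*}
\|\nabla u^N(t)\|_{L^\infty}\le C\sqrt{1+N},\qquad \|\omega^N(t)\|_{BMO}\le C,\\
|u^N(t,x)-u^N(t,y)|\le C|x-y|\,\ell(|x-y|).
\end{gather*}
\end{proposition}

\begin{proof}
\textbf{Bound on the flow.}
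Fix $N$. By \eqref{D} and the smoothness of $u^N$, for every triple of diameter at most $\rho$,
\[
\Big|\frac d{dt}[\Phi_t(a_1),\Phi_t(a_2),\Phi_t(a_3)]\Big|\le C_{N}(t)\min(\rho,\rho^3)\le C\,C_{N}(t)\rho^2\ep(\rho),
\]
where $C_N(t)$ is locally bounded. Hence $t\mapsto\NN(\Phi_t)$ is finite and continuous, and it vanishes at $t=0$. As long as $\NN(\Phi_t)\le\delta$, integrating the bounds of Proposition \ref{area} gives $\NN(\Phi_t)\le C_2t$, with $C_2$ independent of $N$. By continuity, $\NN(\Phi_t)\le\delta$ on $[0,T]$, where $T=\delta/(2C_2)$. We fix such a $t$ and write $\Phi=\Phi_t$.

\medskip\noindent\textbf{Bounds on the velocity.}
We claim that $\|\nabla u_\varphi\|_{L^\infty}\le C$ for every atom $\varphi$ of radius $R\le1$. If $R\le\rho_0$, we apply Lemma \ref{near} with $\rho=R$ and with $a_*$ the centre of $\varphi$. It gives $\varphi\circ\Phi^{-1}=g\circ F^{-1}$, where $g$ is supported in a ball of radius $CR$. By \eqref{first}, $[g]_{1/2}\le CR^{-1/2}$. The claim then follows from Lemma \ref{lip}. If $R>\rho_0$, we apply Lemma \ref{lip} with $F=I$, using \eqref{holder} and $\|\Phi-\mathrm{id}\|_{L^\infty}\le\delta$.

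The velocity generated by $(S_Nh)\circ\Phi^{-1}$ has gradient bounded by $C$, by \eqref{classical} and \eqref{holder}. Thus Lemma \ref{atoms} and \eqref{blocks} give
\[
\|\nabla u^N\|_{L^\infty}\le C+C\sum_{j\le N}\mu_j\le C\sqrt{1+N}.
\]
By \eqref{classical} we also have $\|u_\varphi\|_{L^\infty}\le CR$. Hence, with $r=|x-y|$,
\[
|u^N(x)-u^N(y)|\le Cr+Cr\sum_{2^{-j}\ge r}\mu_j+C\sum_{2^{-j}<r}2^{-j}\le Cr\ell(r).
\]

\medskip\noindent\textbf{Bound in $BMO$.}
Let $B$ be a ball of radius $r$, and let $\ell=\ell(r)$. We estimate the mean oscillation of $\varphi\circ\Phi^{-1}$ on $B$, for an atom of radius $R$. It is at most $C(R/r)^2$ if $R\le r$, and at most $2$ if $r<R\le2^\ell r$. By \eqref{holder}, it is at most $C2^{\eta\ell}(r/R)^{1/2}$ if $R>2^\ell r$. The first and third ranges give bounded geometric sums. The second range contributes at most $C$, by \eqref{blocks} and \eqref{ell}. Since $S_Nh$ is bounded, $\|\omega^N\|_{BMO}\le C$.
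\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the classical relative energy inequality, see \cite[Section 4.4]{L}. Let $v$ be an admissible weak solution. Testing its equation against $u^N$, and using the energy inequality for $v$ and Gronwall's lemma, one has for almost every $t$
\begin{equation}\label{relative}
\|v(t)-u^N(t)\|_{L^2}\le\|v_0-S_Nu_0\|_{L^2}\exp\Big(\int_0^t\|\nabla u^N\|_{L^\infty}\Big).
\end{equation}
By Lemma \ref{atoms}, $\|\omega_0\|_{L^2}\le C$, and so $\|u_0-S_Nu_0\|_{L^2}\le C2^{-N}$. We take $v=u^{N'}$ with $N'\ge N$ in \eqref{relative}. Proposition \ref{apriori} gives
\begin{equation}\label{cauchy}
\sup_{0\le t\le T}\|u^{N'}(t)-u^N(t)\|_{L^2}\le C2^{-N}e^{C\sqrt{1+N}} .
\end{equation}
Therefore $u^N$ converges in $C([0,T];L^2)$. The limit $u$ is a weak solution with datum $u_0$, and it conserves energy. For each $t$, the velocities are bounded and equicontinuous, and $\omega^N(t)$ converges weakly to $\omega(t)$ in $L^2$. The last two bounds of Proposition \ref{apriori} thus pass to the limit, which proves (i).

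Now let $v$ be admissible, with $\|v_0-u_0\|_{L^2}\le d$. By \eqref{relative} and \eqref{cauchy}, for every $N$ and almost every $t\in[0,T]$,
\[
\|v(t)-u(t)\|_{L^2}\le C\big(d+2^{-N}\big)e^{C\sqrt{1+N}} .
\]
We choose the least $N\ge0$ with $2^{-N}\le d$. Then $\sqrt{1+N}\le2\ell(d)$, which proves (ii). If $v_0=u_0$, we let $d\to0$ and conclude that $v=u$.
\end{proof}

\end{document}
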